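\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\mathsf{dist}}
\newcommand{\len}{\mathsf{len}}
\newcommand{\GF}{G\setminus F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}

\title{Labeling for Reachability and Approximate Distances in Directed Planar
Graphs under Any Constant Number of Failures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every fixed $k$, we label the vertices of a weighted directed planar graph
$G$ with labels of size $\tilde O(\mathsf{poly}(1/\eps))$. The labels of $s$,
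$t$ and any set $F$ of at most $k$ vertices determine a
$(1+\eps)$-approximation of the $s$-to-$t$ distance in $\GF$, and they can be
decoded in $\tilde O(\mathsf{poly}(1/\eps))$ time. Such labels were known for
$k=1$ [STOC 25]. For $k=2$, to our knowledge, near-linear space with
polylogarithmic query time was not known even for reachability, and even with a
centralized oracle.
\end{abstract}

\section{Introduction}

A \emph{fault-tolerant distance labeling scheme} gives each vertex of a graph
$G$ a short label. A query consists of a source $s$, a target $t$ and a set $F$
of failed vertices, and it asks for the $s$-to-$t$ distance in $\GF$. The
answer must be computed from the labels of $s$, $t$ and the vertices of $F$
alone. Storing all the labels in one table gives a \emph{fault-tolerant
distance oracle}, so the labeling problem is the harder of the two. We study it
in directed planar graphs, and we begin with the work closest to ours.

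\medskip\noindent
{\bf Directed planar graphs without failures.}
Exact distances require labels of size $\Omega(\sqrt n)$~\cite{GPPR04}.
Thorup~\cite{Tho04} showed that polylogarithmic labels suffice for reachability
and for $(1+\eps)$-approximate distances.

\medskip\noindent
{\bf Directed planar graphs with one failure.}
Bar-Natan et al.~\cite{BCGMW22} gave exact labels of size $\tilde O(n^{2/3})$.
Italiano, Karczmarz and Parotsidis~\cite{IKP21} gave a reachability oracle with
$\tilde O(n)$ space and $\tilde O(1)$ query time. Boneh, Chechik, Golan, Mozes
and Weimann~\cite{BCGMW25} obtained labels of size $\tilde O(1)$ for
reachability and of size $\tilde O(\mathsf{poly}(1/\eps))$ for
$(1+\eps)$-approximate distances. They suggested that an extension to several
failures should exist.

\medskip\noindent
{\bf Planar graphs with several failures.}
For \emph{undirected} planar graphs, Abraham, Chechik and
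Gavoille~\cite{ACG12} gave $(1+\eps)$-approximate labels of polylogarithmic
size that tolerate any number of failures. For directed planar graphs and a
constant number of failures, the exact oracles of Charalampopoulos, Mozes and
Tebeka~\cite{CMT19} need $\tilde O(\sqrt n)$ query time when their space is
near-linear.

\medskip\noindent
{\bf General graphs with several failures.}
Recent labeling schemes approximate distances within a constant factor under
many edge failures~\cite{HLRS26} or vertex failures~\cite{Lon26}. They apply to
undirected graphs and have polynomial label size. In directed graphs, all-pairs
reachability under several failures can be answered quickly with about
quadratic space~\cite{vdBS19}. Almost-linear space was recently achieved for
deciding whether the whole graph stays strongly connected~\cite{ASW26}.

\medskip\noindent
{\bf Our results.}
We extend the theorem of Boneh et al.\ from one failure to any constant number
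of failures. The dependence on $1/\eps$ remains polynomial.

\begin{theorem}\label{thm:main}
Let $G$ be a directed planar graph with $n\ge4$ vertices and edge weights in
$\{0,1,\dots,W\}$, where $W\ge1$. Let $k\ge1$ and $0<\eps\le1$. The vertices of
$G$ have labels of
\[
 \eps^{-O(k^2)}\,(\log n)^{O(k^3)}\,\log^2(nW)
\]
words with the following property. For every set $F$ of at most $k$ vertices
and all $s,t\notin F$, the labels of $F\cup\{s,t\}$ determine a number between
$\dist_{\GF}(s,t)$ and $(1+\eps)\dist_{\GF}(s,t)$. The decoding time satisfies
the same bound as the label size.
\end{theorem}

The answer is $\infty$ exactly when $t$ is unreachable, so the theorem includes
reachability. Edge failures reduce to vertex failures by subdividing the edges.
For fixed $k$ and $\eps$, the labels form an oracle with $\tilde O(n)$ space
and $\tilde O(1)$ query time. For fixed $\eps$ and polynomial weights, their
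size is $n^{o(1)}$ as long as $k=o((\log n/\log\log n)^{1/3})$. The proof does
not use the single-failure scheme.

One would ultimately like a label size that is polynomial in $k$, or
independent of $k$ as in the undirected case. Our bound falls short of this,
and we neither prove nor rule out that such labels exist.

\section{Technical Overview}

\subsection{Challenges in extending \cite{BCGMW25}}
The single-failure scheme cuts a path at a constant number of separator
vertices, and finds each of them from the previous one and the failed vertex.
Two obstacles appear with more failures. The vertex at which the path meets a
separator may depend on several failures, so it is unclear whose label should
hold it. Moreover, a path that travels against the direction of a separator can
cross it arbitrarily often, and failures on both sides can affect it. We cannot
afford an approximation error at every crossing.

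\subsection{Reducing to graphs without failures}
We construct polylogarithmically many subgraphs, and give each vertex
polylogarithmically many \emph{portals}. For every query, some nearly shortest
walk can be cut at portals of the failed vertices so that each part lies in a
subgraph that contains no failure. Thorup's labels for these subgraphs then
answer the query, however often a part crosses a separator.

Families of subgraphs that contain a path and avoid the failures go back to
Weimann and Yuster~\cite{WY13}, and are called replacement path
coverings~\cite{KP21,BCCS26}. They cover paths with few edges. We use the same
random sampling, but we sample whole vertex sets, so a long path can be covered
if it lies in few of these sets. Storing portals at the failed vertices is in
the spirit of~\cite{ACG12}.

\subsection{Eliminating one failure}
The construction is by induction on $k$. Suppose that a failure $f$ lies on a
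shortest path $\pi$ that was chosen in advance. As is common for replacement
paths (see~\cite{DTCR08}), we split $\pi\setminus F$ into $O(k\log n)$ dyadic
intervals. A subpath that visits only $O(k^2)$ of them lies in a sampled
subgraph that avoids $f$, and there the induction applies. So whenever the path
has visited many intervals, we must reroute it through a portal.

If the path moves forward along $\pi$ into a new interval, it passes an
endpoint of that interval, which is a portal. If it makes a short backward
jump, it can afford to make the jump twice and visit a portal in between. Long
backward jumps require planarity. A jump that leaves and re-enters $\pi$ on the
same side can be rerouted by exchanging parts of two crossing paths, as in the
crossing arguments of~\cite{BCGMW25}. A jump that changes sides closes a
separating cycle. We show that only $O(k)$ such cycles can occur close to a
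failure.

\subsection{Reaching a separator that has no failure}
The failures need not lie on the separator that the path meets. In that case we
use a small family of shortest-path trees directed towards the separator. We
may assume that the path follows such a tree as soon as the tree path is
intact. Until then it stays in subtrees that hang from failed vertices. This
restriction lets us take $\pi$ to be a heavy path of one of the trees.

\section{Preliminaries}

All graphs are directed, are embedded in the plane, have non-negative weights,
and have at most $n$ vertices. We put $\ell=\lceil\log_2 n\rceil+1$. Paths are
simple, and walks need not be. In set expressions a path stands for its vertex
set. For vertices of a fixed path, $a<b$ means that $a$ precedes $b$. The
\emph{excess} of a $u$-to-$v$ walk in $\GF$ is its length minus
$\dist_{\GF}(u,v)$. A family of sets or paths has \emph{ply} at most $\beta$ if
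every vertex belongs to at most $\beta$ of its members.

\medskip\noindent
{\bf Reduced weights.}
Let $\pi$ be a shortest path of $G$ that starts at $p$ and has length at most
$r$. Put $\phi(v)=\min\{\dist_G(p,v),\len(\pi)\}$. The \emph{reduced weight} of
an edge $(a,b)$ of weight $w$ is $w+\phi(a)-\phi(b)$. Reduced weights are
non-negative and give $\pi$ length zero. They change the length of a walk by at
most $r$, and they do not change its excess.

\medskip\noindent
{\bf Thorup's labels and separators.}

\begin{lemma}[\cite{Tho04}]\label{lem:thorup}
A directed planar graph with weights in $\{0,\dots,W\}$ has
$(1+\eps)$-approximate distance labels of $O(\eps^{-1}\log n\log(nW))$ words,
which can be decoded within the same time bound.
\end{lemma}

The next lemma is Thorup's decomposition. We derive it in the form that we
need.

\begin{lemma}\label{lem:sep}
For every $G$ and $r>0$ there is a family of pairs $(H,Q)$, where $H$ is a
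subgraph of $G$ and $Q$ is a shortest path of $H$ of length at most $r$, with
two properties. Every vertex lies in $H$ for $O(\ell)$ of the pairs. Every path
of length at most $r$ lies in $H$ and meets $Q$ for some pair.
\end{lemma}

\begin{proof}
Delete the edges heavier than $r$ and treat each connected component
separately. Let $L_0$ consist of the vertices within distance $r$ from an
arbitrary root. For odd (even) $i\ge1$, let $L_i$ consist of the vertices
outside the earlier layers whose distance to (from) those layers is at most
$r$. The layers partition the vertices. A path of length at most $r$ whose
lowest layer is $L_i$ lies in $V_i=L_i\cup L_{i+1}\cup L_{i+2}$. The
shortest-path forests that define the layers form an undirected spanning tree
$T$. A root path of $T$ meets each layer in at most one directed shortest path,
of length at most $r$.

For each $i$, start with the connected components of $G[V_i]$ as pieces. Given
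a piece $H$, there are three root paths of $T$ whose removal leaves components
that each contain at most half of the vertices of $H$
(\cite{LT79}, \cite[Lemma 2.3]{Tho04}). Output $(H,Q)$ for each non-empty
intersection $Q$ of one of these root paths with $H$ and a layer. Then recurse
on the components left in $H$.

The vertices removed before $H$ is reached form a union of root paths. Hence
what remains of a root path in $V_i$ is connected, and it lies inside $H$ or is
disjoint from $H$. So each $Q$ is a directed shortest path, and each piece
yields at most nine pairs. The recursion has depth at most $\ell$. A path in
$V_i$ stays in one piece until one of its vertices is removed.
\end{proof}

\noindent
{\bf Sampling.}

\begin{lemma}\label{lem:sample}
Let $\cB$ be a family of vertex sets of ply at most $\beta$, and let
$\beta,c,k\ge1$. There are $O((2k\beta)^c(c+k)\log(n\beta))$ sets, each a union
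of members of $\cB$, with the following property. If at most $c$ members of
$\cB$ are all disjoint from a set $F$ of at most $k$ vertices, then one of the
sets contains these members and is disjoint from $F$.
\end{lemma}

\begin{proof}
Pick each member independently with probability $p=1/(2k\beta)$, and take the
union. At most $k\beta$ members meet $F$, so with probability at least $1/2$
none of them is picked. Independently, the given members are all picked with
probability at least $p^c$. There are at most $(n\beta+1)^c(n+1)^k$
requirements. By a union bound, the stated number of trials satisfies all of
them with positive probability.
\end{proof}

\section{Approximate Distance Labeling}

The labels are read off from the following structure.

\begin{definition}\label{def:cover}
Let $\cX$ be a family of vertex sets, and let every vertex $v$ have a set
$Z(v)$ of vertices, called its \emph{portals}. Given $F$, put
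$Z(F)=\bigcup_{f\in F}Z(f)$. A \emph{leg} is a walk contained in $X\cup X'$ for
some $X,X'\in\cX$ that are disjoint from $F$. The leg is \emph{thin} if one can
take $X=X'$. A \emph{route} is a concatenation of legs in which consecutive
legs meet at vertices of $Z(F)$.

The pair $(\cX,Z)$ is a \emph{$(k,r,\eta)$-cover} if, whenever $|F|\le k$ and
$\dist_{\GF}(u,v)\le r$, there is a $u$-to-$v$ route of excess at most $\eta$.
For a path $Q$ of length zero, the pair is a \emph{$(k,r,\eta)$-cover anchored
at $Q$} if this holds whenever $F\cap Q=\emptyset$ and $v\in Q$, with a route
whose last leg is thin. A cover of either kind has \emph{size} at most $S$ if
$|\cX|\le S$ and $|Z(v)|\le S^2$ for every $v$.
\end{definition}

For $\rho\ge1$, let $S(k,\rho)$ be the least $S$ such that covers of both kinds
and of size at most $S$ exist in all graphs whenever $r\le\rho\eta$. Taking
$\cX=\{V(G)\}$ shows that $S(0,\rho)=1$. Adding all singletons to $\cX$ and
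making every vertex a portal shows that $S(k,\rho)\le n+1$. We call the latter
the \emph{trivial cover}.

\begin{theorem}\label{thm:cover}
For all $k\ge 1$ and $\rho\ge1$ we have
$S(k,\rho)\le\rho^{O(k^2)}\ell^{O(k^3)}$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For each $r\in\{1,2,4,\dots,2^{\lceil\log_2(nW)\rceil}\}$ take a
$(k,r,\eps r/6)$-cover $(\cX,Z)$ of size at most $S=S(k,6/\eps)$. For each $r$
and all $X,X'\in\cX$, the label of $v$ stores:
\begin{enumerate}
\item whether $v\in X\cup X'$;
\item for every $p\in Z(v)\cup\{v\}$ that lies in $X\cup X'$, the identity of
$p$ and its label from Lemma~\ref{lem:thorup} in $G[X\cup X']$, with accuracy
$\eps/3$.
\end{enumerate}

\paragraph{Size.}
A label holds $O(S^4\log(nW))$ of Thorup's labels, so
Theorem~\ref{thm:cover} gives the stated bound.

\paragraph{Decoding and Correctness.}
For each $r$, build a graph on $Z(F)\cup\{s,t\}$. For every set $X\cup X'$ that
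is disjoint from $F$, join each ordered pair of these vertices in $X\cup X'$ by
an edge. Its weight is the decoded distance in $G[X\cup X']$. Return the least
$s$-to-$t$ distance over all $r$. This takes
$O(k^2S^6\eps^{-1}\log n\log^2(nW))$ time.

Every edge of finite weight stands for a walk in $\GF$ that is no longer than
the edge. So the answer is at least $d=\dist_{\GF}(s,t)$. If $1\le d<\infty$,
consider the $r$ with $d\le r<2d$. Its cover has a route of length at most
$(1+\eps/3)d$, and each leg of the route gives an edge. The answer is therefore
at most $(1+\eps/3)^2d\le(1+\eps)d$. If $d=0$, the cover for $r=1$ has a route
whose length is an integer less than $1$, and the answer is $0$.
\end{proof}

\subsection{Reduction to two lemmas}

From now on $k\ge1$ and $0<\eta\le r$, and we put
\[
 \rho=r/\eta,\qquad \mu=100k^2\ell^3 .
\]
The first lemma eliminates a failure that lies on a known shortest path. We
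prove it in Section~\ref{sec:elim}.

\begin{lemma}\label{lem:elim}
Let $\cB$ be a family of vertex sets of $G$, and let $\Pi$ be a family of
shortest paths of $G$ of length at most $r$. Suppose that both have ply at most
$\beta$. For some $A\le(\beta\rho)^{O(k)}(k\ell)^{O(k^2)}$ there are a family
$\cY$ of at most $A$ vertex sets, and sets $Z_0(v)$ of at most
$A\cdot S(k-1,\mu\rho)^2$ vertices each, with the following property.

Let $|F|\le k$, let $\pi\in\Pi$, and let $f\in F\cap\pi$. Let $R$ be a shortest
path of $\GF$ of length at most $r$. Suppose that $R\setminus\pi$ is contained
in the union of at most $2k+1$ members of $\cB$, none of which contains $f$.
Then $\GF$ has a walk with the endpoints of $R$ and excess at most $\eta$ that
is a concatenation of at most $\mu$ walks, called \emph{windows}, such that
\begin{enumerate}
\item consecutive windows meet at vertices of
$Z_0(F)=\bigcup_{g\in F}Z_0(g)$, and
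\item every window is contained in a member of $\cY$ that does not contain $f$.
\end{enumerate}
\end{lemma}

The second lemma handles paths that end on a separator without failures. We
derive it from the first in Section~\ref{sec:anchor}.

\begin{lemma}\label{lem:anchor}
For every path $Q$ of length zero, $G$ has a $(k,r,3\eta)$-cover anchored at
$Q$ of size at most $\rho^{O(k)}(k\ell)^{O(k^2)}\,S(k-1,3\mu\rho)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
We first construct a $(k,r,6\eta)$-cover of $G$. For each pair $(H,Q)$ from
Lemma~\ref{lem:sep}, build the following.
\begin{enumerate}
\item[(a)] Apply Lemma~\ref{lem:elim} to $H$ with $\Pi=\{Q\}$ and
$\cB=\{V(H)\setminus Q\}$. For each $Y\in\cY$, take a
$(k-1,2r,\eta/\mu)$-cover of $H[Y]$.
\item[(b)] Give $H$ the reduced weights for $Q$. By Lemma~\ref{lem:anchor},
take a $(k,2r,3\eta)$-cover anchored at $Q$. Do the same in the reverse of $H$.
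\end{enumerate}
Call the vertex sets of all these covers \emph{local}. Let $\cX$ be the result
of applying Lemma~\ref{lem:sample} to the local sets with $c=1$. Every local
set that is disjoint from $F$ then lies in a member of $\cX$ that is disjoint
from $F$. Let $Z(v)$ be the union of the portal sets of $v$ in all these covers
and of the sets $Z_0(v)$ from (a).

\paragraph{Correctness.}
Let $R$ be a shortest $u$-to-$v$ path in $\GF$, of length at most $r$. Take a
pair $(H,Q)$ such that $R$ lies in $H$ and meets $Q$.

Suppose that $Q$ contains a failure. Lemma~\ref{lem:elim} gives at most $\mu$
windows. Each has length at most $2r$ and lies in a graph $H[Y]$ that contains
at most $k-1$ failures. The cover of $H[Y]$ replaces the window by a route that
is longer by at most $\eta/\mu$. Together these routes form a route of excess
at most $2\eta$.

Otherwise, pick $q\in R\cap Q$. Both parts of $R$ have reduced length at most
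$2r$. By (b) there are a $u$-to-$q$ route whose last leg is thin and a
$q$-to-$v$ route whose first leg is thin. The two thin legs together form one
leg, so $q$ need not be a portal. We obtain a route of excess at most $6\eta$.

\paragraph{Size.}
Every vertex lies in $O(\ell)$ of the graphs $H$. So the local sets have ply at
most $\beta=\rho^{O(k)}(k\ell)^{O(k^2)}S(k-1,6\mu\rho)$, and
$|Z(v)|\le\beta^2$ for a suitable choice of the constants. If $\beta>n$ we use
the trivial cover instead. Otherwise $\log(n\beta)=O(\ell)$ and
$|\cX|=O(k^2\ell\beta)$. Replacing $\eta$ by $\eta/6$, here and in
Lemma~\ref{lem:anchor}, gives
\[
 S(k,\rho)\le\rho^{O(k)}(k\ell)^{O(k^2)}\,S(k-1,36\mu\rho).
\]
Over the $k$ levels of this recurrence, the second argument stays below
$\rho(k\ell)^{O(k)}$. Hence $S(k,\rho)\le\rho^{O(k^2)}(k\ell)^{O(k^3)}$. This
proves the theorem for $k\le\ell$. For $k>\ell$ the trivial cover suffices,
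since $n+1\le2^\ell$.
\end{proof}

\section{Anchored Covers (Proof of Lemma~\ref{lem:anchor})}\label{sec:anchor}

Write $Q=(q_1,\dots,q_m)$ and $\theta=\eta/\ell$. For an index $x$, let
$\nu(x)\le\ell$ be the number of ones in its binary representation. The
\emph{truncations} of $x$ are the numbers obtained by keeping its $i$ leading
ones and zeroing the rest, for $1\le i<\nu(x)$. Define
\[
 \Phi_x(z)=\dist_G(z,q_x)+\theta\nu(x),
\]
and define the \emph{cluster} of $x$ as
\[
 C_x=\{z:\ \Phi_x(z)\le2r,\text{ and }\Phi_x(z)<\Phi_y(z)
       \text{ for every truncation $y$ of $x$}\}.
\]

\begin{claim}\label{cl:ply}
The clusters have ply $O(\ell^2\rho)$.
\end{claim}

\begin{proof}
Suppose that $z\in C_x\cap C_{x'}$, where $x<x'$ and both indices have their
lowest one in position $j$. Then $y=x'-2^j$ is a truncation of $x'$, and $y>x$.
Since $Q$ has length zero,
\[
 \dist_G(z,q_x)\ge\dist_G(z,q_y)>\dist_G(z,q_{x'})+\theta .
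\]
The distances from $z$ to the vertices $q_x$ with $z\in C_x$ lie in $[0,2r]$.
So each of the $\ell$ values of $j$ accounts for at most $2r/\theta+1$ clusters
that contain $z$.
\end{proof}

Fix a shortest-path tree of $G$ directed towards $q_x$. If $z'$ lies on the
tree path from $z$, then for every $y$,
\begin{equation}\label{eq:tree}
 \Phi_y(z')\ge\Phi_y(z)-\dist_G(z,z'),\qquad\text{with equality for }y=x .
\end{equation}
Hence the tree path from a vertex of $C_x$ stays in $C_x$. Let $T_x$ be the
subtree induced by $C_x$, and partition it into heavy paths~\cite{ST83}. The
\emph{level} of a vertex in $T_x$ is the number of light edges on its path to
the root, and it is less than $\ell$. A path to the root meets at most one
heavy path of each level, and the levels do not increase along it.

\paragraph{The cover.}
Let $\Pi$ consist of the heavy paths of all the trees $T_x$. They are shortest
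paths of length at most $2r$. Let $\cB$ consist of
\begin{itemize}
\item the clusters $C_x$,
\item the sets $C_x^d=\{z\in C_x:\text{the level of $z$ in $T_x$ is not }d\}$
for $0\le d<\ell$, and
\item the vertex sets of the heavy paths.
\end{itemize}
Both families have ply $O(\ell^3\rho)$. Apply Lemma~\ref{lem:elim} to them,
with $2r$ in place of $r$. For each $Y\in\cY$, take a
$(k-1,3r,\eta/\mu)$-cover of $G[Y]$, and a $(k-1,3r,\eta/\mu)$-cover of
$G[Y\cup Q]$ anchored at $Q$.

Let $\cX$ contain the sets of all these covers. Also apply
Lemma~\ref{lem:sample} to the clusters with $c=1$, and add $Y'\cup Q$ to $\cX$
for each resulting set $Y'$. Let $Z(v)$ be the union of $Z_0(v)$ and the portal
sets of $v$ in all these covers. The size is as claimed.

\paragraph{Choosing the path.}
Let $|F|\le k$, let $F\cap Q=\emptyset$, and let $v=q_{x^*}$ satisfy
$\dist_{\GF}(u,v)\le r$. Among $x^*$ and its truncations, let $x$ be the
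smallest index that minimizes $\dist_{\GF}(u,q_x)+\theta\nu(x)$. This minimum
is at most $r+\eta\le2r$. Let $R$ be a shortest $u$-to-$q_x$ path in $\GF$. The
walk $R\cdot Q[q_x,v]$ has excess at most $\theta\ell=\eta$.

Put $\nu=\nu(x)$, and let $x_1<\dots<x_\nu=x$ be $x$ and its truncations, so
that $\nu(x_i)=i$. If $\min_i\Phi_{x_i}(z)\le2r$, the \emph{class} of $z$ is
the smallest $i$ that attains this minimum. Every vertex of $R$ has a class. A
vertex of class $i$ lies in $C_{x_i}$, and in no $C_{x_j}$ with $j>i$.
By~\eqref{eq:tree}, its path to the root of $T_{x_i}$ consists of vertices of
class $i$. Call the vertex \emph{blocked} if this path meets $F$.

If $z\in R$ has class $i$ and is not blocked, then
\[
 \dist_{\GF}(u,q_{x_i})+\theta i\le\len(R[u,z])+\Phi_{x_i}(z)
 \le\len(R[u,z])+\Phi_x(z)\le\len(R)+\theta\nu .
\]
By the choice of $x$, this forces $i=\nu$. We may therefore reroute $R$ along
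$T_x$ from its first unblocked vertex, if it has one. Now $R$ consists of
blocked vertices, followed by a possibly empty path of $T_x$ whose vertices
have class $\nu$.

\paragraph{Correctness.}
Suppose that no failure has a class. Then no vertex is blocked, so
$R\subseteq C_x$. All vertices of $C_x$ have class $\nu$, so $C_x$ is disjoint
from $F$. Thus $R\cdot Q[q_x,v]$ is a single thin leg.

Otherwise, let $i$ be the least class of a failure. Among the failures of class
$i$, let $f$ have the least level $d$ in $T_{x_i}$. Let $\pi$ be the heavy path
of $T_{x_i}$ that contains $f$. The class of a vertex of $R$ is either $\nu$ or
the class of a failure, so it is at least $i$. We cover $R\setminus\pi$ as
follows.
\begin{itemize}
\item A vertex of class $j>i$ lies in $C_{x_j}$, which does not contain $f$. At
most $k$ values of $j$ occur.
\item A vertex of class $i$ whose level is not $d$ lies in $C_{x_i}^d$, which
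does not contain $f$.
\item A blocked vertex of class $i$ and level $d$ has a failure of class $i$ on
its tree path. That failure has level $d$, by the choice of $d$, so it lies on
the same heavy path. The unblocked vertices of $R$ of class $i$ and level $d$
lie on one further heavy path. So at most $k$ heavy paths of $T_{x_i}$ other
than $\pi$ occur, and none of them contains $f$.
\end{itemize}
These are at most $2k+1$ members of $\cB$, so Lemma~\ref{lem:elim} applies to
$R$. Append $Q[q_x,v]$ to the last window. Every window has length at most $3r$
and lies in a set $Y$, or for the last window $Y\cup Q$, that contains at most
$k-1$ failures. Replace the last window by a route of the anchored cover of
$G[Y\cup Q]$. Replace each other window by a route of the cover of its graph
$G[Y]$. The result is a $u$-to-$v$ route whose last leg is thin and whose
excess is at most $\eta+\eta+\mu\cdot\eta/\mu=3\eta$. \qed

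\section{Eliminating a Failure (Proof of Lemma~\ref{lem:elim})}\label{sec:elim}

Put
\[
 \delta=\eta/\mu,\qquad L=\lceil2r/\delta\rceil+2,\qquad M=4k+9 .
\]
Whenever a path $\pi\in\Pi$ is under discussion, lengths and distances refer to
the reduced weights for $\pi$. Thus $\pi$ has length zero, and the path $R$ of
the lemma has length at most $2r$. The covers used below are built for the
original weights. This causes no conflict, because excess is the same for both.

\subsection{The sets and the portals}

\paragraph{Arms, sections and marks.}
Build a balanced binary tree whose leaves are the vertices of $\pi$ in order.
Its nodes define the \emph{dyadic intervals} of $\pi$, which have ply at most
$\ell$. For $g\in\pi$ and a dyadic interval $D$ that contains $g$, the part of
$D$ before $g$ and the part of $D$ after $g$ are \emph{arms of $g$}. An arm is
the disjoint union of fewer than $\ell$ dyadic intervals, namely siblings of
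ancestors of $g$. These intervals are its \emph{sections}. The first and last
vertices of its sections are its \emph{marks}.

\begin{observation}\label{obs:arms}
If $|F|\le k$ and $F$ meets $\pi$, then $\pi\setminus F$ can be partitioned
into at most $2k$ arms of vertices of $F$.
\end{observation}

\begin{proof}
The part of $\pi$ before the first failure is an arm, and so is the part after
the last failure. For consecutive failures $g<g'$, take the smallest dyadic
interval that contains both. Its two halves split the vertices between $g$ and
$g'$ into an arm of $g$ and an arm of $g'$, either of which may be empty.
\end{proof}

\paragraph{Hops and turns.}
Prolong an arm $\sigma$ slightly into a face at each end. Every other edge that
touches $\sigma$ then does so from the left or from the right. A \emph{hop} of
$\sigma$ is a path from some $y\in\sigma$ to some $y'\in\sigma$ with $y'<y$
that has no internal vertex on $\sigma$. A hop is \emph{one-sided} if it leaves
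$y$ and enters $y'$ on the same side. Otherwise it is a \emph{turn}.

\begin{observation}\label{obs:planar}
Let $t$ be a hop from $y$ to $y'$, and let $C$ be the cycle
$t\cdot\sigma[y',y]$.
\begin{enumerate}
\item[(a)] If $t$ is a turn, then $C$ separates the vertices of $\sigma$ after
$y$ from the vertices of $\sigma$ before $y'$.
\item[(b)] If $t$ is one-sided, and $t'$ is a one-sided hop on the same side
from $p$ to $p'$ with $y'<p'<y<p$, then $t$ and $t'$ share an internal vertex.
\end{enumerate}
\end{observation}

\begin{proof}
The cycle $C$ is a simple closed curve, and the two sides of $\sigma[y',y]$ lie
in different regions of its complement. The part of $\sigma$ after $y$ avoids
$C$. It lies in the region opposite to the side on which $t$ leaves $y$. In the
same way, the part before $y'$ lies in the region opposite to the side on which
$t$ enters $y'$. This proves (a). In (b), the vertex $p$ and the last edge of
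$t'$ lie in different regions. So an internal vertex of $t'$ lies on $C$, and
this vertex is not on $\sigma$.
\end{proof}

\paragraph{Blocks.}
A strongly connected component of $G$ that meets $\pi$ does so in a subpath.
Let $\hat p$ be the last vertex of this subpath, and put
$\psi(z)=\dist_G(\hat p,z)$. On the subpath, $\psi$ is finite and
non-increasing. Split the subpath into \emph{blocks} according to the value of
$\lfloor\psi/\delta\rfloor$. Doing this for every component partitions $\pi$
into subpaths.

\begin{observation}\label{obs:blocks}
If $b<a$ on $\pi$ and $\dist_G(a,b)\le2r$, then $\pi[b,a]$ meets at most $L$
blocks.
\end{observation}

\begin{proof}
The two vertices lie in the same component, and $0\le\psi(b)-\psi(a)\le2r$.
\end{proof}

\paragraph{The sets.}
Let $\cB_1$ consist of $\cB$ and all unions of at most $L$ consecutive blocks
of a path in $\Pi$. Its ply is at most $\beta(1+L^2)$. We use
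Lemma~\ref{lem:sample} in three ways, each time with one excluded vertex.
\begin{enumerate}
\item Apply it to $\cB_1$ with $c=4k+1$.
\item For each $\pi\in\Pi$, apply it to the dyadic intervals of $\pi$ with
$c=4k(M+3)$. This gives $\ell^{O(k^2)}$ subsets of $\pi$.
\item Apply it with $c=1$ to all the subsets from step 2, which have ply
$\beta\ell^{O(k^2)}$.
\end{enumerate}
Let $\cY_0$ consist of all unions of one set from step 1 and one set from step
3. Then $|\cY_0|\le(\beta\rho)^{O(k)}(k\ell)^{O(k^2)}$, and for every vertex
$f$ the following holds.
\begin{itemize}
\item[$(\ast)$] If at most $4k+1$ members of $\cB_1$ and at most $4k(M+3)$
dyadic intervals of one path all avoid $f$, then they are contained in a member
of $\cY_0$ that avoids $f$.
\end{itemize}
Let $\cY$ consist of all unions of at most five members of $\cY_0$. For each
$Y\in\cY_0$, fix a $(k-1,r,\delta)$-cover $(\cX_Y,Z_Y)$ of $G[Y]$ of size at
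most $S'=S(k-1,\mu\rho)$.

\paragraph{The portals.}
The set $Z_0(g)$ contains the following vertices.
\begin{enumerate}
\item[(P1)] The marks of every arm of $g$, on every $\pi\in\Pi$ that contains
$g$.
\item[(P2)] The set $Z_Y(g)$, for every $Y\in\cY_0$ that contains $g$.
\item[(P3)] One vertex for each choice of an arm $\sigma$ as in (P1), two
sections $J'<J$ of $\sigma$, a side, a set $Y\in\cY_0$, sets $X,X'\in\cX_Y$,
and an integer $0\le i\le\lceil3r/\delta\rceil$. It is the last vertex of $J$,
if there is one, at which a one-sided hop on that side starts that ends in
$J'$, lies in $X\cup X'$, and has length at most $i\delta$.
\end{enumerate}

\paragraph{Size.}
There are $O(\beta\ell^3|\cY_0|S'^2\mu\rho)$ choices in (P3), and this also
bounds the number of vertices in (P1) and (P2). So $\cY$ and $Z_0$ have the
sizes stated in the lemma.

\subsection{Cutting the path into windows}

Fix $F$, $\pi$, $f$ and $R$ as in the lemma, and fix the partition of
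Observation~\ref{obs:arms}. From now on, arms, sections and marks are those of
this partition. All marks belong to $Z_0(F)$. The \emph{end blocks} of an arm
are the first and the last block that meet it. Any other block that meets the
arm is contained in it.

Among the shortest paths of $\GF$ that have the endpoints of $R$ and use only
vertices of $R\cup\pi$, choose one with the fewest edges outside $\pi$. Call it
$R$ again. It still satisfies the hypothesis of the lemma. If $R$ visits $a$
and later $b$, where $a<b$ lie on the same arm $\sigma$, then
$R[a,b]=\sigma[a,b]$ by this choice. Call the maximal common subpaths of $R$
and $\sigma$ the \emph{runs} on $\sigma$. Each run lies, on $\sigma$, entirely
before the run that $R$ visited before it. Consecutive runs are therefore
joined by a hop.

Cut $R$ at all the marks that it visits. This gives at most
$4k\ell+1\le5k\ell$ \emph{stretches}. A stretch that is a single edge between
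two marks lies in two sections, and we make it a window. In any other stretch,
every run stays inside one section. Call a hop between consecutive runs of such
a stretch a \emph{jump} if its ends lie in different sections. Along a stretch,
the section visited on an arm moves strictly backward at each jump of that arm,
and it does not change otherwise. So a stretch has at most $2k\ell$ jumps.

Call a subpath of such a stretch \emph{light} if, for every arm $\sigma$ and
every end block $B$ of $\sigma$, it contains at most $M$ jumps of $\sigma$ with
both ends in $B$.

\begin{claim}\label{cl:light}
A light subpath $P$ is contained in a member of $\cY_0$ that avoids $f$.
\end{claim}

\begin{proof}
By hypothesis, $P\setminus\pi$ lies in at most $2k+1$ members of $\cB$ that
avoid $f$. Consider an arm $\sigma$. If $P$ has only one run on $\sigma$, that
run lies in one section.

Suppose that $P$ has several runs on $\sigma$. Let $a$ be the end of the first
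run and $b$ the start of the last. Then $P\cap\sigma\subseteq\sigma[b,a]$ and
$\dist_G(a,b)\le2r$. By Observation~\ref{obs:blocks}, the vertices of
$P\cap\sigma$ outside the end blocks lie in one member of $\cB_1$ that is
contained in $\sigma$. The runs that meet an end block $B$ are consecutive, and
all but the first and last of them are contained in $B$. Since $P$ is light,
these runs lie in at most $M+3$ sections.

There are at most $2k$ arms, and none of them contains $f$. So $(\ast)$
applies.
\end{proof}

Let $h$ be a jump from $z$ to $z'$, and let $h\subseteq Y\in\cY_0$ with
$f\notin Y$. We say that $h$ is \emph{replaceable in $Y$} if $\GF$ has a
$z$-to-$z'$ walk of excess at most $4\delta$ with the following form. It can be
cut at between $1$ and $2\ell$ vertices of $Z_0(F)$, so that every part lies in
the union of $Y$ and two sections. The following claim is proved in
Section~\ref{sec:replace}.

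\begin{claim}\label{cl:replace}
Let $P$ be a subpath of a stretch, and let $P\subseteq Y\in\cY_0$ with
$f\notin Y$. Suppose that $P$ contains $M$ jumps of an arm $\sigma$ whose ends
all lie in one block $B$. Then one of these jumps is replaceable in $Y$.
\end{claim}

We now finish the proof of Lemma~\ref{lem:elim}. Scan each stretch from its
start. Take the shortest prefix $P$ of the unscanned part that contains $M$
jumps of some arm with all their ends in one end block of that arm. This prefix
is light. By Claims~\ref{cl:light} and~\ref{cl:replace}, one of those jumps is
replaceable. Substitute its replacement, cut the replacement at its portals,
and resume the scan at the end of that jump. When no such prefix exists, the
unscanned part is light and the scan stops.

At most $10k^2\ell^2$ jumps are replaced in total. The resulting walk has
excess at most $40k^2\ell^2\delta\le\eta$. It is cut at vertices of $Z_0(F)$
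into at most $5k\ell+20k^2\ell^3\le\mu$ windows. A window consists of at most
one light subpath and at most two parts of replacements, or else it lies in two
sections. By $(\ast)$, any two sections lie in a member of $\cY_0$ that avoids
$f$. So every window lies in the union of at most five members of $\cY_0$ that
avoid $f$. This union belongs to $\cY$. \qed

\subsection{Finding a replaceable jump (Proof of Claim~\ref{cl:replace})}
\label{sec:replace}

Consider one of the $M$ jumps, say $h$ from $z$ to $z'$. Let $m$ be the first
vertex of the section of $z$. Then $z'<m\le z$, and so $m\in B$. As a subpath
of $R$, the jump $h$ is a shortest path of $\GF$.

\paragraph{Short jumps.}
Suppose that $\len(h)\le4\delta$. The walk $h\cdot\sigma[z',z]\cdot h$ has
excess $\len(h)$. Cut it at the marks on $\sigma[z',z]$, of which $m$ is one.
Every part lies in the union of $Y$ and two sections, so $h$ is replaceable.

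\paragraph{Long jumps.}
Suppose that $\len(h)>4\delta$. The set $Y$ contains at most $k-1$ failures,
and $h$ has original length at most $r$. So the cover $(\cX_Y,Z_Y)$ gives a
$z$-to-$z'$ route $h^*$ in $G[Y]\setminus F$ with
$\len(h^*)\le\len(h)+\delta$. If $h^*$ has more than one leg, it passes through
a portal from (P2), and $h$ is replaceable.

Otherwise $h^*\subseteq X\cup X'$ for some $X,X'\in\cX_Y$ that are disjoint
from $F$, and we may assume that $h^*$ is a path. Let $y'$ be the first vertex
of $h^*$ that lies on $\sigma$ before $m$. Let $y$ be the previous vertex of
$h^*$ on $\sigma$. Then $t=h^*[y,y']$ is a hop with $y'<m\le y$ and
$\len(t)\le3r$. Let $J$ and $J'$ be the sections of $y$ and $y'$. They are
distinct.

\begin{claim}\label{cl:onesided}
If $t$ is one-sided, then $h$ is replaceable in $Y$.
\end{claim}

\begin{proof}
Let $\lambda\le\len(t)$ be the least length of a one-sided hop from $y$ to $J'$
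that lies in $X\cup X'$ and is on the same side as $t$. Apply (P3) with
$i=\lceil\lambda/\delta\rceil$ at the failure whose arm is $\sigma$. This gives
a portal $p\in J$ with $p\ge y$. It also gives a one-sided hop
$t'\subseteq X\cup X'$ on the same side, from $p$ to some $p'\in J'$, with
$\len(t')\le\lambda+\delta$.

We find a $y$-to-$y'$ walk through $p$ that lies in $X\cup X'\cup J\cup J'$ and
has length at most $\len(t)+\delta$. If $p=y$, take $t$. If $p'\le y'$, take
$\sigma[y,p]\cdot t'\cdot\sigma[p',y']$. In the remaining case $y'<p'<y<p$, and
by Observation~\ref{obs:planar}(b) the two hops share an internal vertex $w$.
The walk $t[y,w]\cdot t'[w,p']$ contains a hop with the same first and last
edges, so its length is at least $\lambda$. Therefore
\[
 \len\bigl(\sigma[y,p]\cdot t'[p,w]\cdot t[w,y']\bigr)
 \le\len(t)+\len(t')-\lambda\le\len(t)+\delta .
\]
Substituting the walk for $t$ in $h^*$ gives a walk in $\GF$ of excess at most
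$2\delta$. It passes through $p$ and lies in $Y\cup J\cup J'$.
\end{proof}

\paragraph{The jumps cannot all give turns.}
Let $h_1,\dots,h_M$ be the jumps in their order on $R$, and suppose that none
of them is replaceable. Then each is longer than $4\delta$ and gives a turn. We
attach the index $i$ to the objects defined above for $h_i$, and note that
$m_1>m_2>\dots>m_M$. Write $d(\cdot,\cdot)$ for distances in $\GF$.

Let $C_i$ be the cycle $t_i\cdot\sigma[y_i',y_i]$. It avoids $F$ and contains
$m_i$. Since $\sigma$ has length zero, every $w\in C_i$ satisfies
\begin{equation}\label{eq:near}
 d(z_i,w)\le\len(h_i)+\delta
 \qquad\text{and}\qquad
 d(w,z_i')\le\len(h_i)+\delta .
\end{equation}
For $j\ge i+2$, the shortest path $R[z_i,z_j']$ contains $h_i$, $h_{i+1}$ and
$h_j$. Hence
\begin{equation}\label{eq:far}
 d(z_i,z_j')>\len(h_i)+\len(h_j)+4\delta .
\end{equation}
By~\eqref{eq:near} and~\eqref{eq:far}, the cycles with odd indices are pairwise
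disjoint.

Put $a=m_1\in C_1$ and $b=m_M\in C_M$, and recall that $M$ is odd. Let $I$ be
the set of odd $i$ with $1<i<M$. It has $2k+3$ elements. For $i\in I$, the
subpath $\sigma[y_i',y_i]$ contains $m_i$ and contains neither $a$ nor $b$. So
it lies strictly between $b$ and $a$, and in particular inside $B$. By
Observation~\ref{obs:planar}(a), $C_i$ separates $a$ from $b$. For $j>i$ in
$I$, the cycle $C_j$ is disjoint from $C_i$ and contains $m_j<y_i'$. It
therefore lies on the same side of $C_i$ as $b$.

Let $\hat p$ and $\psi$ be the vertex and the function that define $B$. Let
$\gamma$ be a shortest $\hat p$-to-$b$ path in $G$. The walk
$\pi[a,\hat p]\cdot\gamma$ goes from $a$ to $b$, so it meets $C_i$ for every
$i\in I$. Let $w_i$ be the first vertex of the walk on $C_i$. These vertices
appear along the walk in increasing order of $i$, and none of them is in $F$.
Deleting $F$ splits the two paths $\pi[a,\hat p]$ and $\gamma$ into at most
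$2k+2$ subpaths in total. So for some $i<j$ in $I$, the vertices $w_i$ and
$w_j$ lie, in this order, on the same subpath. We claim that
\begin{equation}\label{eq:short}
 d(z_i,w_i)+d(w_i,w_j)\le\len(h_i)+2\delta .
\end{equation}

If the subpath belongs to $\pi[a,\hat p]$, then $d(w_i,w_j)=0$,
and~\eqref{eq:short} follows from~\eqref{eq:near}. Otherwise it belongs to
$\gamma$, and
\[
 d(w_i,w_j)\le\psi(w_j)-\psi(w_i)\le\psi(b)-\psi(w_i).
\]
If $w_i\in\sigma[y_i',y_i]$, then $w_i$ and $b$ both lie in $B$. The last
difference is then less than $\delta$, and~\eqref{eq:short} again follows
from~\eqref{eq:near}. If $w_i\in t_i$, then because $y_i'\in B$,
\[
 \psi(b)<\psi(y_i')+\delta\le\psi(w_i)+\len(h_i^*[w_i,y_i'])+\delta .
\]
Also $d(z_i,w_i)\le\len(h_i^*[z_i,w_i])$. So the left side of~\eqref{eq:short}
is at most $\len(h_i^*)+\delta\le\len(h_i)+2\delta$. This
proves~\eqref{eq:short} in all cases.

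Adding the bound $d(w_j,z_j')\le\len(h_j)+\delta$ from~\eqref{eq:near} gives
$d(z_i,z_j')\le\len(h_i)+\len(h_j)+3\delta$, which contradicts~\eqref{eq:far}.
Hence one of the jumps is replaceable. \qed

\end{document}
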